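\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}
\def\K{\mathcal K}
\def\e{\varepsilon}
\def\x{\mathbf x}
\def\y{\mathbf y}
\def\z{\mathbf z}

\begin{document}

\title{Exact Ramsey numbers for tight cycles in $k$-uniform hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every integer $k\ge3$ and all sufficiently large $n$, we show that the Ramsey number of the $k$-uniform tight cycle on $n$ vertices is $n+n/\gcd(n,k)-1$. This proves, in an exact form, a conjecture of Haxell, \L uczak, Peng, R\"odl, Ruci\'nski and Skokan. The asymptotic value was found by these authors for $k=3$ and by Pfenninger for $n$ divisible by $k$. We also show that the tight path on $n$ vertices has Ramsey number $n+\lfloor n/k\rfloor-1$.
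\end{abstract}

\maketitle

\section{Introduction}

Paths and cycles are among the few graphs whose Ramsey numbers are known exactly. Gerencs\'er and Gy\'arf\'as~\cite{GG} proved that $R(P_n)=n+\lfloor n/2\rfloor-1$. By work of Bondy and Erd\H os~\cite{BE}, Rosta~\cite{Ro}, and Faudree and Schelp~\cite{FS}, $R(C_n)$ equals $3n/2-1$ for even $n\ge6$ and $2n-1$ for odd $n\ge5$. We extend these results to uniform hypergraphs.

A \emph{$k$-graph} is a family of $k$-subsets of a vertex set. The \emph{tight cycle} $C^k_n$ has $n$ cyclically ordered vertices, and its edges are the sets of $k$ consecutive vertices. A linear order gives the \emph{tight path} $P^k_n$ in the same way. By a \emph{coloring of $V$} we always mean a red/blue coloring of the $k$-subsets of $V$. The \emph{Ramsey number} $R(F)$ of a $k$-graph $F$ is the least $N$ such that every coloring of an $N$-set contains a monochromatic copy of $F$.

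Haxell, \L uczak, Peng, R\"odl, Ruci\'nski and Skokan~\cite{HLP} showed that $R(C^3_n)$ is asymptotic to $4n/3$ when $3\mid n$ and to $2n$ otherwise. Their conjecture for general $k$ (see also~\cite{LP}) is that
\begin{equation}\label{eq:conj}
R(C^k_n)=\Big(1+\frac1{\gcd(n,k)}+o(1)\Big)n .
\end{equation}
For $n$ divisible by $k$ it was confirmed by Lo and Pfenninger~\cite{LP} when $k=4$, and then by Pfenninger~\cite{Pf} for all $k$. To our knowledge, the cases with $k\ge4$ and $k\nmid n$ were open, and no exact value for long tight cycles or paths was known for any $k\ge3$. We determine these values. For triple systems the answer is the following.

\begin{theorem}\label{thm:three}
For all sufficiently large $n$,
\[
R(C^3_n)=\begin{cases}4n/3-1&\text{if }3\mid n,\\ 2n-1&\text{otherwise.}\end{cases}
\]
\end{theorem}

This is a special case of Theorem~\ref{thm:main} below. Throughout the paper we put
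\[
d=\gcd(n,k)\qquad\text{and}\qquad q=k/d .
\]

\subsection{Lower bound constructions and main result}
For disjoint sets $A$ and $B$, the \emph{layer} $\K_h(A,B)$ consists of the $k$-subsets of $A\cup B$ with exactly $h$ vertices in $A$. Following H\`an, Han and Zhao~\cite{HHZ}, we record how a cycle or path meets $A$ by a \emph{binary representation}. Here each vertex of $A$ is written as $1$ and each vertex of $B$ as $0$. The lower bounds are known~\cite{HLP,LP}. Their two color classes are the two parity barriers studied in~\cite{HHZ}.

\begin{construction}\label{cons}
Let $|B|=n-1$. A $k$-subset of $A\cup B$ is red if it has an odd number of vertices in $A$, and blue otherwise.
\end{construction}

\begin{proposition}\label{prop:lower}
This coloring has no monochromatic $C^k_n$ if $|A|=n/d-1$, and no monochromatic $P^k_n$ if $|A|=\lfloor n/k\rfloor-1$.
\end{proposition}

\begin{proof}
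In the binary representation of a monochromatic cycle or path, the numbers of ones in two consecutive edges have the same parity and differ by at most one. So all edges have the same number $h$ of ones, and $h\ge1$ because $|B|<n$. A path therefore has at least $\lfloor n/k\rfloor$ ones. A cycle has exactly $hn/k$ ones. This forces $q\mid h$, and so $hn/k\ge n/d$.
\end{proof}

Our main result says that Construction~\ref{cons} cannot be improved by even one vertex.

\begin{theorem}[Main Result]\label{thm:main}
For every $k\ge3$ there is $n_0$ such that for all $n\ge n_0$,
\[
R(C^k_n)=n+\frac n{\gcd(n,k)}-1\qquad\text{and}\qquad R(P^k_n)=n+\Big\lfloor\frac nk\Big\rfloor-1 .
\]
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}}
Construction~\ref{cons} is not the only coloring that attains the bound, and the next definition allows for the others. A coloring of an $N$-set $V$ is \emph{$(q,\e)$-extremal} if there are a partition $V=A\cup B$, a multiple $j$ of $q$ with $0\le j\le k-q$, and alternating colors $c_j,c_{j+1},\dots,c_{j+q}$ such that
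\[
\Big||A|-\frac{j+q}{k+q}N\Big|\le\e N
\]
and at most $\e N^k$ sets are wrong. Here a set is \emph{wrong} if it lies in $\K_h(A,B)$ for some $j\le h\le j+q$ and its color is not $c_h$.

\begin{theorem}[Nonextremal Case]\label{thm:NE}
For $k\ge3$ and $\e>0$ there is $\gamma>0$ such that the following is true for large $n$. If $(1-\gamma)(1+q/k)n\le N\le2n$, then every coloring of an $N$-set that is not $(q,\e)$-extremal contains a monochromatic $C^k_n$.
\end{theorem}

\begin{theorem}[Extremal Case]\label{thm:E}
For $k\ge3$ there is $\e>0$ such that the following is true for large $n$.
\begin{enumerate}
\item[(a)] Every $(q,\e)$-extremal coloring of a set of size $n+n/d-1$ contains a monochromatic $C^k_n$.
\item[(b)] Every $(1,\e)$-extremal coloring of a set of size $n+\lfloor n/k\rfloor-1$ contains a monochromatic $P^k_n$.
\end{enumerate}
\end{theorem}

Take $\e$ from Theorem~\ref{thm:E}. The formula for cycles then follows from Proposition~\ref{prop:lower} and Theorems~\ref{thm:NE} and~\ref{thm:E}(a). For paths, apply Theorem~\ref{thm:NE} to the cycle on $k\lceil n/k\rceil$ vertices, which contains $P^k_n$ and has $q=1$, and then use Theorem~\ref{thm:E}(b).

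Our strategy comes from the work of H\`an, Han and Zhao~\cite{HHZ} on Hamilton $(k/2)$-cycles under minimum degree conditions. They show that a failure to connect two ends forces a parity barrier. Near such a barrier they correct the binary representation by one short path, a \emph{bridge}, and then complete the cycle. We carry out both steps with no degree condition, using the second color in its place.

Several other ideas are borrowed. Reducing long cycles to connected matchings is \L uczak's method~\cite{Lu}. Passing to small random subsets and their blow-ups follows Lang and Sanhueza-Matamala~\cite{LS}. Controlling the length of a cycle by permuting the vertices of an edge is the viewpoint of Sankar~\cite{Sa}.

\subsection{Recognizing and breaking the parity barriers}\label{sec:parity}
In this subsection only the residue of $n$ modulo $k$ matters. Fix a coloring of a set $S$ with $|S|>k$. Two $k$-sets are \emph{adjacent} if they share $k-1$ vertices, and connectedness of a family refers to this relation. A layer is connected, and so is a union of consecutive layers. A \emph{component} is a maximal connected monochromatic family. Two distinct components are \emph{neighbors} if they contain adjacent sets. Neighbors have different colors.

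A \emph{block} is an ordered $k$-set. A \emph{walk of residue $r$} from a block $\x$ to a block $\y$ is a sequence $\x\,z_1\cdots z_t\,\y$ of vertices with $t\equiv r\pmod k$, in which any $k$ consecutive terms form a $k$-set of the color of $\x$. The $z_i$ are its \emph{inner vertices}. Residues add when walks are concatenated. A block is \emph{suitable} if there is a walk of residue $n$ from it to itself. A component is \emph{suitable} if one of its members has a suitable ordering.

Write $\x\sim\y$ if $\y$ can be reached from $\x$ by changing one entry at a time, through blocks of a single color. This is an equivalence relation. Listing these blocks one after another gives a walk of residue $0$ from $\x$ to $\y$. Every member of the component of $\x$ has an ordering $\y\sim\x$.

For a $k$-set $e$ and $v\notin e$, let $I(e,v)$ be the set of $x\in e$ for which $e-x+v$ has the color of $e$. Let $\Gamma_e$ be the graph on $e$ in which two vertices are joined if some $I(e,v)$ contains both. We call the connected components of $\Gamma_e$ its \emph{pieces}.

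\begin{fact}\label{fact:swap}
If the size of every piece of $\Gamma_e$ is divisible by $q$, then $e$ has a suitable ordering. In particular, a component containing all $k$-subsets of a $(k+1)$-set is suitable.
\end{fact}

\begin{proof}
If $x,y\in I(e,v)$, then the changes $(x,y)\to(v,y)\to(v,x)\to(y,x)$ swap $x$ and $y$ in any ordering of $e$. So permuting vertices inside the pieces produces an equivalent block. Order $e$ as $\x=(x_1,\dots,x_k)$ so that positions congruent modulo $d$ receive vertices of the same piece. Let $0\le r<k$ with $r\equiv n\pmod k$. As $d\mid r$, the block $\x'=(x_{r+1},\dots,x_k,x_1,\dots,x_r)$ is equivalent to $\x$. Putting $x_1\cdots x_r$ in front of a walk of residue $0$ from $\x'$ to $\x$ shows that $\x$ is suitable.
\end{proof}

The next lemma plays the role of the Connecting Lemma of~\cite{HHZ}. Ma and Rong~\cite{MR} obtained a related dichotomy under a codegree condition.

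\begin{lemma}[Layer Lemma]\label{lem:layer}
Let $C$ be a component that is not suitable and has at least two neighbors. Then $C=\K_h(A,B)$ for a partition $S=A\cup B$ and some $h$ with $q\nmid h$, $|A|>h$ and $|B|>k-h$. Moreover, $C$ has exactly two neighbors, one containing $\K_{h-1}(A,B)$ and the other containing $\K_{h+1}(A,B)$.
\end{lemma}

\begin{proof}
Say $C$ is red, and let $e\in C$. By Fact~\ref{fact:swap}, $\Gamma_e$ is disconnected. So $e$ splits into nonempty parts $e_1,e_2$ such that every $I(e,v)$ lies inside one of them. In particular $e+v$ contains a blue $k$-set. All blue $k$-subsets of $e+v$ lie in one component, which we call $D(e,v)$. Every blue set adjacent to $e$ lies in some $D(e,v)$.

If $x\in e$ is in neither $I(e,v)$ nor $I(e,v')$, then $e-x+v$ and $e-x+v'$ are blue, so $D(e,v)=D(e,v')$. Hence
\begin{equation}\label{eq:D}
D(e,v)\ne D(e,v')\quad\text{implies}\quad\{I(e,v),I(e,v')\}=\{e_1,e_2\}.
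\end{equation}
Call $e$ \emph{two-sided} if $D(e,v)$ is not the same for all $v$. In that case \eqref{eq:D} shows that every $I(e,v)$ equals $e_1$ or $e_2$, and that both occur. Put $A=e_1\cup\{v:I(e,v)=e_1\}$ and $B=S\setminus A$. Then $D(e,\cdot)$ takes one value on $A\setminus e$ and another on $B\setminus e$. Also, for $x\in e$ and $v\notin e$,
\begin{equation}\label{eq:star}
e-x+v\text{ is red if and only if $x$ and $v$ lie in the same one of $A,B$.}
\end{equation}

Adjacent members $e,e'$ of $C$ are both adjacent to a blue subset of $e\cup e'$. Since $C$ has two neighbors, it follows that some $e\in C$ is two-sided. Let $(A,B)$ be its partition, and let $e'=e-x+v$ be a red set adjacent to $e$, say with $x,v\in A$. Pick $u\in B\setminus e$. Then $e'$ is adjacent to a member of $D(e,v)$ and to $e-x+u\in D(e,u)$. So $e'$ is two-sided as well. Let $(A',B')$ be its partition, named so that $v\in A'$.

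We apply \eqref{eq:star} to both $e$ and $e'$. A vertex $y\notin e\cap e'$ completes $e\cap e'$ to a red set exactly when $y\in A$, and also exactly when $y\in A'$. In particular $x\in A'$. For $y\in e\cap e'$, the set $e-y+v=e'-y+x$ is red exactly when $y\in A$, and also exactly when $y\in A'$. Thus $A'=A$.

As $C$ is connected, all its members satisfy \eqref{eq:star} with the same partition. Therefore $C=\K_h(A,B)$ with $h=|e_1|$, where $|A|>h$ and $|B|>k-h$. The pieces of $\Gamma_e$ are $e_1$ and $e_2$, so $q\nmid h$ by Fact~\ref{fact:swap}. The sets outside $C$ that are adjacent to a member of $C$ are those of the layers $h-1$ and $h+1$. These layers are blue and connected, which gives the last assertion.
\end{proof}

When $q\nmid h$, the layer $\K_h(A,B)$ contains no $C^k_n$. Our second lemma shows that one vertex which may act both as $0$ and as $1$ removes this obstruction.

\begin{lemma}[Bridge Lemma]\label{lem:bridge}
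Let $0<h<k<n$. The vertices of $C^k_n$ can be labeled with one symbol $*$ and $n-1$ symbols from $\{0,1\}$ so that every edge avoiding $*$ has $h$ ones, and every edge containing $*$ has $h-1$ or $h$ ones.
\end{lemma}

\begin{proof}
Let $\theta=h/k$, let $r$ be the fractional part of $n\theta$, and put $x=\max\{0,\theta-r\}$ and $y=x+r-\theta$. Then $x,y\in[0,1)$ and $x+(n-1)\theta\equiv y\pmod1$. Use the labels $*\,b_1\cdots b_{n-1}$, where
\[
b_t=\lfloor x+t\theta\rfloor-\lfloor x+(t-1)\theta\rfloor .
\]
Any $k$ consecutive $b_t$ sum to $h$. For $0\le i\le k-1$, the first $k-1-i$ of them sum to $h+\lfloor y-r-i\theta\rfloor$, and the last $i$ sum to $-\lfloor y-i\theta\rfloor$. Since $0\le r<1$, the total is $h-1$ or $h$.
\end{proof}

\subsection*{Notation}
We write $e-x+v$ for $(e\setminus\{x\})\cup\{v\}$, and $w(X)$ for $\sum_{v\in X}w(v)$. A statement under the assumption $\alpha\ll\beta$ is claimed for all $\alpha>0$ that are small enough in terms of $\beta$ and $k$. The constants in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $k$.

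\section{Nonextremal case -- proof of Theorem~\ref{thm:NE}}

A \emph{cover} of a family $C$ of $k$-subsets of $S$ is a function $w\colon S\to[0,1]$ with $w(e)\ge1$ for all $e\in C$. Its \emph{weight} is $w(S)$. A \emph{sample} from $V$ is a sequence of $s$ independent uniformly random vertices. When they are distinct, we identify the sample with the set $S$ of its entries and give it the induced coloring.

\begin{lemma}[Structure Lemma]\label{lem:S}
Let $1/s\ll\gamma\ll\e,1/k$. Suppose that in a coloring of an $s$-set every suitable component has a cover of weight at most $(\frac1{k+q}+\gamma)s$. Then the coloring is $(q,\e)$-extremal.
\end{lemma}

\begin{lemma}[Cover Lemma]\label{lem:C}
Let $1/n\ll1/s\ll\gamma\ll1/k$ and $n\le N\le2n$. Suppose that a coloring of an $N$-set $V$ has no monochromatic $C^k_n$. Then, with probability at least $3/4$, a sample has distinct entries and each of its suitable components has a cover of weight at most $(\frac n{kN}+3\gamma)s$.
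\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:NE}]
Let $1/n\ll1/s\ll\gamma\ll\e'\ll\e,1/k$, and consider a coloring of an $N$-set $V$ with no monochromatic $C^k_n$. We have $\frac n{kN}\le\frac1{k+q}+\gamma$. So by Lemma~\ref{lem:C} and Lemma~\ref{lem:S} (with $4\gamma$), a sample $S$ is $(q,\e')$-extremal with probability at least $3/4$. We transfer this property to $V$.

For a $(k-1)$-set $f$ and a color $c$, let $A_{f,c}$ be the set of $v\in V\setminus f$ such that $f+v$ has color $c$. The \emph{statistics} of a set $W\subseteq V$ for $(f,c)$ are $|W\cap A_{f,c}|/|W|$ and, for each $h$, the numbers of red and of blue $k$-subsets of $W$ with $h$ vertices in $A_{f,c}$, divided by $|W|^k$. Condition on $k-1$ entries of the sample forming $f$. Each other entry changes a statistic of the sample by at most $1/s$. By McDiarmid's inequality and a union bound, with probability at least $3/4$ the statistics of $S$ and $V$ differ by at most $\e'$ for all $f\subseteq S$ and both colors.

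Fix $S$ with both properties, and let $A,B,j,c_j,\dots,c_{j+q}$ witness that it is $(q,\e')$-extremal. There are $\Omega(s^{k-1})$ sets $f\subseteq S$ of size $k-1$ with $|f\cap A|=j$, so one of them lies in only $O(\e')s$ wrong sets. For this $f$, the set $A^*=A_{f,c_{j+1}}$ satisfies $|A\triangle(A^*\cap S)|=O(\e')s$. Hence $A^*\cap S$ witnesses that $S$ is $(q,O(\e'))$-extremal. Comparing statistics shows that $A^*$ witnesses that $V$ is $(q,\e)$-extremal.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:S}}
Let $T$ be the graph whose nodes are the components of the coloring, with neighbors joined. The following claim expresses the simple connectivity of the adjacency relation. A topological statement of the same nature underlies Pfenninger's proof~\cite{Pf}.

\begin{claim}\label{clm:tree}
$T$ is a tree.
\end{claim}

\begin{proof}
Clearly $T$ is connected. Fix an edge $CC'$ of $T$, and call a pair of adjacent $k$-sets \emph{crossing} if one is in $C$ and the other in $C'$. A set adjacent to both members of a crossing pair lies in $C\cup C'$. So three pairwise adjacent sets span an even number of crossing pairs.

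We show that every closed sequence of $k$-sets, with consecutive terms adjacent, has an even number of crossing steps. This suffices, because a cycle of $T$ through $CC'$ would give such a sequence with one crossing step.

Let $S=\{1,\dots,s\}$, define the \emph{height} of a set as the sum of its elements, and use induction on the total height of the sequence. A sequence with one term has no steps. Otherwise let $e$ be a highest term. The terms before and after it are $e-x+x'$ and $e-y+y'$, with $x'<x$ and $y'<y$. If these two are equal, delete $e$ and merge them. If they are adjacent, delete $e$. In the remaining case $x\ne y$ and $x'\ne y'$, say $x<y$. Then replace $e$ by $e-y+x'$, which is lower than $e$ and adjacent to all three sets. Each operation lowers the total height and preserves the parity of the number of crossing steps.
\end{proof}

\begin{claim}\label{clm:two}
Let $1/s\ll\gamma\ll\e,1/k$ and $|S|=s$. Suppose that $w,w'\colon S\to[0,1]$ satisfy $w(S),w'(S)\le(\frac1{k+q}+\gamma)s$, and that $\max\{w(e),w'(e)\}\ge1$ for every $k$-set $e$. Then $q=1$. Moreover, there are $0\le j<k$ and disjoint sets $A_0,B_0$ with
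\[
|A_0|\ge\Big(\frac{j+1}{k+1}-\e\Big)s,\qquad|B_0|\ge\Big(\frac{k-j}{k+1}-\e\Big)s,
\]
such that $w<1$ on $\K_j(A_0,B_0)$ and $w'<1$ on $\K_{j+1}(A_0,B_0)$.
\end{claim}

\begin{proof}
Otherwise there is a sequence of counterexamples with $k,q,\e$ fixed, $\gamma\to0$ and $s\to\infty$. We may assume that the distribution of $(w(v),w'(v))$ for a uniform $v\in S$ converges weakly to a probability measure $\mu$ on $[0,1]^2$. Both coordinates have mean at most $1/(k+q)$ under $\mu$. Let $P$ be the support of $\mu$. Every neighborhood of a point of $P$ eventually contains the pairs of linearly many vertices. Hence
\begin{equation}\label{eq:P}
\text{every sum of $k$ points of $P$, repetitions allowed, has a coordinate at least $1$.}
\end{equation}

Choose a point $z$ of the convex hull of $P$ whose larger coordinate is as small as possible. Both its coordinates are at most $1/(k+q)$. It is not an interior point of the hull, so it lies on a segment between two points $u,u'\in P$. Write $(k+1)z=au+bu'$ with $a,b\ge0$ and $a+b=k+1$.

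There are integers $0\le a'\le a$ and $0\le b'\le b$ with $a'+b'=k$. For any such pair, apply \eqref{eq:P} to $a'u+b'u'$. This shows that $q=1$, and that in some coordinate
\[
au+bu'=1\qquad\text{and}\qquad(a-a')u+(b-b')u'=0 .
\]
If $a$ is not an integer, then $u$ and $u'$ both vanish in this coordinate, which is absurd. The cases $a=0$ and $b=0$ fail in the same way. So $a$ and $b$ are positive integers. Using both $(a-1,b)$ and $(a,b-1)$ as $(a',b')$, we find after renaming that $u=(1/a,0)$ and $u'=(0,1/b)$.

For $(x,y)\in P$, apply \eqref{eq:P} to $(a-1)u+(b-1)u'+(x,y)$. It gives $x\ge1/a$ or $y\ge1/b$. So $ax+by\ge1$ on $P$, with equality only at $u$ and $u'$. The mean of $ax+by$ is at most $1$, so $\mu$ is concentrated on $u$ and $u'$. The bounds on the two means now give $\mu(u)=a/(k+1)$ and $\mu(u')=b/(k+1)$.

Put $j=a-1$. Let $A_0$ and $B_0$ consist of the vertices whose pair is at distance less than $k^{-3}$ from $u$ and from $u'$, respectively. On $\K_j(A_0,B_0)$ we have $w\le(a-1)/a+k^{-2}<1$, and on $\K_{j+1}(A_0,B_0)$ we have $w'\le(b-1)/b+k^{-2}<1$. Far along the sequence these sets have the required sizes, a contradiction.
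\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:S}]
By Ramsey's theorem and Fact~\ref{fact:swap}, there is a suitable component. For each suitable $C$, let $w_C$ be the given cover and put
\[
L_C=\{e:w_C(e)<1\}.
\]
This family is disjoint from $C$. It is connected, since from any member we can move to a fixed set of $k$ lightest vertices without increasing $w_C$. Moreover, $\Omega(s)$ vertices have $w_C(v)<1/k$. So by Ramsey's theorem and Fact~\ref{fact:swap} again, $L_C$ meets a suitable component. Therefore the components meeting $L_C$ all belong to one branch $T_C$ of $T-C$, and this branch has a suitable node.

Choose a suitable $C$ for which $T_C$ has the fewest nodes, and let $C'$ be a suitable node of $T_C$ closest to $C$. Then $C\in T_{C'}$, since otherwise $T_{C'}$ would be properly contained in $T_C$.

\medskip
\noindent\textit{Case 1. $C$ and $C'$ are neighbors.}
Now $T_C$ and $T_{C'}$ are the two sides of the edge $CC'$, so $L_C\cap L_{C'}=\emptyset$. Apply Claim~\ref{clm:two} to $w_C$ and $w_{C'}$ with $\e/2$. We get $q=1$, $\K_j(A_0,B_0)\subseteq L_C$ and $\K_{j+1}(A_0,B_0)\subseteq L_{C'}$. Each member of one of these two layers is adjacent to a member of the other. As $CC'$ is the only edge of $T$ between the two sides, the layers lie in $C'$ and $C$, respectively. So they are monochromatic, with different colors. Distributing the at most $\e s$ remaining vertices between $A_0$ and $B_0$ shows that the coloring is $(1,\e)$-extremal.

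\medskip
\noindent\textit{Case 2. The path from $C'$ to $C$ has inner nodes $D_1,\dots,D_t$ with $t\ge1$.}
Lemma~\ref{lem:layer} applies to every $D_i$. Write $D_1=\K_{j+1}(A,B)$, with the parts named so that $C'\supseteq\K_j(A,B)$.

Suppose that $i<t$, that $D_i=\K_h(A,B)$, and that the preceding node contains layer $h-1$. Then $D_{i+1}\supseteq\K_{h+1}(A,B)$. Given $x\in A$ and $u\in B$, choose $e\in\K_{h+1}(A,B)$ with $x\in e$ and $u\notin e$. Since $e\in D_{i+1}$ and $e-x+u\in D_i$, the partition that defines $D_{i+1}$ separates $x$ from $u$. So this partition is $\{A,B\}$, and $D_{i+1}=\K_{h+1}(A,B)$. By induction, $D_i=\K_{j+i}(A,B)$ for all $i$, and $C\supseteq\K_{j'}(A,B)$ with $j'=j+t+1$. No multiple of $q$ lies strictly between $j$ and $j'$.

We claim that
\begin{equation}\label{eq:sizes}
|A|\le j'\Big(\frac1{k+q}+\gamma\Big)s\qquad\text{and}\qquad|B|\le(k-j)\Big(\frac1{k+q}+\gamma\Big)s .
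\end{equation}
By symmetry it suffices to prove the first bound, and we may assume $|A|\ge k$. The $k$-sets with at least $j'$ vertices in $A$ form a connected family that meets $C$ and avoids $D_t$. This family cannot enter $T_C$, so $w_C\ge1$ on it.

Let $\alpha$ and $\beta$ be the averages of $w_C$ on $A$ and on $B$. Averaging over the layers $k$ and $j'$ gives $k\alpha\ge1$ and $j'\alpha+(k-j')\beta\ge1$. Since $w_C(S)<s/k$, the first inequality implies $\lambda:=k\beta<1$. The second reads $\alpha\ge\beta+(1-\lambda)/j'$. Thus
\[
w_C(S)\ge\lambda\,\frac sk+(1-\lambda)\frac{|A|}{j'}\ge\lambda\,w_C(S)+(1-\lambda)\frac{|A|}{j'} .
\]
So $|A|\le j'w_C(S)$, which proves \eqref{eq:sizes}.

Adding the two bounds in \eqref{eq:sizes} gives $j'-j\ge q$, as $\gamma$ is small. Hence $q\mid j$ and $j'=j+q$. The layers $j,\dots,j+q$ are monochromatic with alternating colors. By \eqref{eq:sizes}, $|A|$ is within $k\gamma s$ of $\frac{j+q}{k+q}s$. So the coloring is $(q,\e)$-extremal.
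\end{proof}

\subsection{Proof of Lemma~\ref{lem:C}}
We use two standard tools. The first is the counting form of a theorem of Erd\H os~\cite{Er}, and follows from $t$ applications of Jensen's inequality. A \emph{transversal} of an array with $t$ rows is a $t$-tuple with one entry from each row.

\begin{fact}\label{fact:box}
If $|V|=N$ and $\mathcal X\subseteq V^t$ has at least $pN^t$ members, then at least $p^{m^t}N^{tm}$ arrays in $V^{t\times m}$ have all their transversals in $\mathcal X$.
\end{fact}

The second is the weak hypergraph regularity lemma (see, e.g.,~\cite[Section~2]{HHZ}). A $k$-tuple of disjoint vertex sets is \emph{$\xi$-regular} if its edge density changes by at most $\xi$ whenever each set is replaced by a subset of relative size at least $\xi$.

\begin{theorem}\label{thm:reg}
For $\xi>0$ there is $t_0$ such that every $k$-graph on $N\ge t_0$ vertices has a partition $V_0,V_1,\dots,V_t$ with $1/\xi\le t\le t_0$, $|V_0|\le\xi N$ and $|V_1|=\dots=|V_t|$, in which all but at most $\xi t^k$ of the $k$-tuples from $V_1,\dots,V_t$ are $\xi$-regular.
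\end{theorem}

Fix a coloring of $V$. An \emph{$M$-blow-up} of $(v_1,\dots,v_t)\in V^t$ assigns to each $v_i$ a list of $M$ \emph{clones}, subject to two conditions. All $t(M+1)$ vertices are distinct. Replacing members of a $k$-subset of $\{v_1,\dots,v_t\}$ by their clones never changes its color.

\begin{claim}\label{clm:blow}
Let $t\ge k$ and $1/N\ll\delta\ll\eta,1/t,1/M$. Then all but at most $\eta N^t$ members of $V^t$ have at least $\delta N^{tM}$ $M$-blow-ups.
\end{claim}

\begin{proof}
Suppose not, and put $p=2^{-\binom tk-1}\eta$. Then there is a family $\mathcal X$ of at least $pN^t$ exceptional tuples that have distinct entries and induce the same coloring of $\{1,\dots,t\}$. Apply Fact~\ref{fact:box} with $m=M+1$. At least half of the resulting arrays have distinct entries, and each of these is an $M$-blow-up of its first column. So some member of $\mathcal X$ has at least $\frac12p^{(M+1)^t}N^{tM}\ge\delta N^{tM}$ blow-ups, a contradiction.
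\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:C}]
There are finitely many colorings of an $(s+k)$-set. So we can fix $M$ such that, in any of them, every walk can be replaced by one with the same ends, the same residue and at most $M$ inner vertices. Let
\[
1/n\ll1/m\ll\beta\ll\delta'\ll\delta,\xi\ll\eta\ll1/M,1/s .
\]

Say that a block $\y$ is \emph{linked to} a block $\z$ if, for every $U\subseteq V$ with $|U|\le\beta N$, the following three walks exist: walks of residues $0$ and $n$ from $\y$ to $\z$, and a walk of residue $0$ from $\z$ to $\y$. In each of them we require at most $M$ inner vertices, all distinct and outside $U$.

For a block $\x$, let $Z_\x$ be the set of blocks $\z$ such that $\x\z$ is a monochromatic tight path. Replacing the entries of $\x$ from left to right shows that $\x\sim\z$, using only the vertices of $\x$ and $\z$. If $|Z_\x|\ge\delta N^k$, let $Y_\x$ be the set of blocks that are linked to at least two thirds of the members of $Z_\x$. Otherwise let $Y_\x=\emptyset$. All members of $Y_\x$ have the color of $\x$. A \emph{tile} is a product of $k$ disjoint $m$-sets that is contained in $Y_\x$.

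\begin{claim}\label{clm:tiles}
For every $\x$, any family of vertex-disjoint tiles covers at most $n+\gamma N$ vertices.
\end{claim}

\begin{proof}
Suppose that $p$ disjoint tiles cover more, where $p\le N/(km)$. Split each tile into $m$ disjoint blocks, and let $\y_i,\y_i'$ be two of the blocks of the $i$th tile. Indices are taken modulo $p$.

For $i=1,\dots,p$ in turn, we join $\y_i'$ to $\y_{i+1}$. Both are linked to at least $\delta N^k/3$ common blocks. Choose such a block $\z_i$, a walk from $\y_i'$ to $\z_i$, and a walk from $\z_i$ to $\y_{i+1}$, each time avoiding all vertices chosen before. This is possible because at most $p(2M+3k)\le\beta N$ vertices are chosen in total. Give the very first walk residue $n$ and all other walks residue $0$.

Together with the paths $\y_i\y_i'$, these walks form a monochromatic tight cycle. Its length is at most $\beta N\le n$ and is congruent to $n$ modulo $k$. It meets at most $\beta N$ of the blocks into which the tiles were split. The untouched blocks of the $i$th tile can be inserted between $\y_i$ and $\y_i'$, one at a time. They contain at least $n+\gamma N-k\beta N\ge n$ vertices in total. So at some point the cycle has exactly $n$ vertices, a contradiction.
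\end{proof}

\begin{claim}\label{clm:dual}
For every $\x$ there is $w_\x\colon V\to[0,1]$ with $w_\x(V)\le n/k+\gamma N$ such that $w_\x(\y)\ge1$ for all but at most $\eta N^k$ blocks $\y\in Y_\x$.
\end{claim}

\begin{proof}
Apply Theorem~\ref{thm:reg} to the $k$-graph of the sets that have an ordering in $Y_\x$. Let $\mathcal R$ be the $k$-graph on $\{1,\dots,t\}$ formed by the $\xi$-regular tuples of density at least $2\xi$. All but $O(\xi)N^k\le\eta N^k$ members of $Y_\x$ belong to edges of $\mathcal R$.

Take an edge of $\mathcal R$ and subsets of size at least $\xi|V_1|$ in its $k$ clusters. These subsets span at least $\xi^{k+1}|V_1|^k$ members of $Y_\x$, and a $1/k!$ fraction of them visit the clusters in the same order. So the subsets contain a tile, by Fact~\ref{fact:box}.

Let $\mu$ be a maximum fractional matching of $\mathcal R$, of total weight $\nu$. For each edge $e$ of $\mathcal R$ we can now greedily choose $\lfloor(1-\xi)\mu(e)|V_1|/m\rfloor$ tiles, all disjoint. They cover at least $k\nu|V_1|-2\xi N$ vertices. So $\nu|V_1|\le n/k+\gamma N$ by Claim~\ref{clm:tiles}. By linear programming duality, $\mathcal R$ has a cover of weight $\nu$. Give each vertex the value of its cluster, and give $V_0$ the value $0$.
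\end{proof}

Now let $S$ be a sample. With probability at least $3/4$, its entries are distinct and the following hold.
\begin{enumerate}
\item[(i)] $|Z_\x|\ge\delta N^k$ for every block $\x$ in $S$.
\item[(ii)] For all but at most $\delta N^k/3$ tuples $\z\in V^k$, the $(s+k)$-tuple $(S,\z)$ has at least $\delta'N^{(s+k)M}$ $M$-blow-ups.
\item[(iii)] $w_\x(\y)\ge1$ for all disjoint blocks $\x,\y$ in $S$ with $\y\in Y_\x$.
\item[(iv)] $w_\x(S\setminus\x)\le(\frac n{kN}+2\gamma)s$ for every block $\x$ in $S$.
\end{enumerate}
Indeed, every $1$-blow-up of $\x$ is a member of $Z_\x$, so (i) fails with probability at most $s^k\eta$ by Claim~\ref{clm:blow}. The same claim with $\eta\delta$ in place of $\eta$, and Markov's inequality, bound the failure probability of (ii) by $3\eta$. For the last two properties we condition on $\x$. Claim~\ref{clm:dual} gives the bound $s^{2k}\eta$ for (iii), and Hoeffding's inequality gives $s^ke^{-2\gamma^2s}$ for (iv).

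Fix such an $S$. Let $C$ be a suitable component of $S$, and let $\x$ be an ordering of one of its members that is suitable in $S$. Every $e\in C$ has an ordering $\y$ with $\y\sim\x$ in $S$. We show that $\y\in Y_\x$.

By (i), at least two thirds of the blocks $\z\in Z_\x$ have the property in (ii). Fix one of them. Inside $S\cup\z$ we have $\y\sim\x\sim\z$, and $\x$ is suitable. So $S\cup\z$ contains the three walks in the definition of being linked, each with at most $M$ inner vertices, possibly repeated. A set $U$ of size at most $\beta N$ contains a clone in at most $(s+k)M\beta N^{(s+k)M}$ blow-ups. Hence some blow-up has no clone in $U$. Replacing the inner vertices of each walk by distinct clones shows that $\y$ is linked to $\z$. Thus $\y\in Y_\x$.

Finally, restrict $w_\x$ to $S$ and raise it to $1$ on the vertices of $\x$. By (iii) the result is a cover of $C$. By (iv) its weight is at most $(\frac n{kN}+2\gamma)s+k\le(\frac n{kN}+3\gamma)s$.
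\end{proof}

\section{The extremal case -- proof of Theorem~\ref{thm:E}}

In this section and the next, let
\[
1/n\ll\e\ll\rho\ll\alpha_0\ll\alpha_1\ll\dots\ll\alpha_{k-1}\ll1/k .
\]
We treat both parts of Theorem~\ref{thm:E} together, setting $q=1$ in part (b). Let $F$ be the required cycle or path, and call its vertices \emph{positions}. Let $A,B,j,c_j,\dots,c_{j+q}$ witness that the given coloring of the $N$-set $V$ is $(q,\e)$-extremal. In both parts,
\begin{equation}\label{eq:AB}
|A|=\frac{(j+q)n}k+O(\e)N,\qquad|B|=\frac{(k-j)n}k+O(\e)N,\qquad|A|,|B|\ge\frac N{3k}.
\end{equation}
A $t$-set with $1\le t\le k$ is \emph{good} if it lies in at most $\sqrt\e N^{k-t}$ wrong sets, and \emph{exceptional} otherwise. By double counting, at most $2^k\sqrt\e N^t$ sets of size $t$ are exceptional.

\subsection{Proof overview}
We follow the three steps of the extremal case in~\cite{HHZ}.
\begin{itemize}
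\item[\textit{Step 0.}] Assign to each vertex $v$ a layer $h(v)$ in which it can be used. This will be $j+q$ for the good vertices of $A$, and $j$ for the good vertices of $B$.
\item[\textit{Step 1.}] Show that $v$ is the middle vertex of many short paths of color $c_{h(v)}$. If $j<h(v)<j+q$, such a path serves as a bridge.
\item[\textit{Step 2.}] Choose a binary representation of $F$, and extend the short paths to a copy of $F$.
\end{itemize}

For Step 2 we need a definition. An \emph{$h$-pattern} is a labeling of the positions by $0$, $1$ and $*$ with the following properties. Every edge without a star has exactly $h$ ones, every star lies in $k$ edges, and any two stars are at least $3k$ positions apart. The \emph{word} of a star is the sequence of labels of the $2k-2$ other positions in its edges.

A vertex $v$ \emph{fits} a word of length $2k-2$ \emph{in color $c$} if there are at least $\rho N^{2k-2}$ tight paths $u_1\cdots u_{k-1}\,v\,u_k\cdots u_{2k-2}$ of color $c$ in which $u_1\cdots u_{2k-2}$ has this word as its binary representation.

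\begin{lemma}[Embedding Lemma]\label{lem:embed}
Let $j\le h\le j+q$ and fix an $h$-pattern. Suppose that distinct exceptional vertices are assigned to the stars, each fitting the word of its star in color $c_h$. Suppose also that $A$ has at least as many good vertices as there are ones, and $B$ has at least as many good vertices as there are zeros. Then there is a copy of $F$ in color $c_h$.
\end{lemma}

The proof is given in Section~\ref{sec:def}.

\subsection{Step 0 -- Classifying the vertices}
For $v\in V$ and $j\le h<j+q$, let $\mathcal L_h(v)$ be the family of $(k-1)$-sets $f\not\ni v$ such that $|f\cap A|=h$ and $f+v$ has color $c_h$. Let $h(v)$ be the least such $h$ with $|\mathcal L_h(v)|\ge\alpha_hN^{k-1}$. If there is none, let $h(v)=j+q$.

If $v\in A$, then $f+v$ is wrong for every $f\in\mathcal L_h(v)$. So the good vertices of $A$ have $h(v)=j+q$. If $v\in B$ and $|f\cap A|=j$, then $f\in\mathcal L_j(v)$ unless $f+v$ is wrong. So the good vertices of $B$ have $h(v)=j$.

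Suppose that $h=h(v)>j$. The minimality of $h$ and the fact that $c_{h-1}\ne c_h$ give the following.
\begin{equation}\label{eq:below}
\text{For all but at most $\alpha_{h-1}N^{k-1}$ sets $f\not\ni v$ with $|f\cap A|=h-1$, the set $f+v$ has color $c_h$.}
\end{equation}

\subsection{Step 1 -- Short paths and bridges}
A \emph{window} of a word is a set of $k-1$ consecutive places.

\begin{lemma}\label{lem:fit}
Let $v\in V$ and $h=h(v)$. Consider a binary word of length $2k-2$ in which the number of ones in each window belongs to $\{h-1,h\}\cap\{j,\dots,j+q-1\}$. Then $v$ fits this word in color $c_h$.
\end{lemma}

\begin{proof}
Call a map from the places of the word to $V$ \emph{proper} if it sends ones to $A$, zeros to $B$, and every window with $h$ ones to a member of $\mathcal L_h(v)$. If $h=j+q$, there are no such windows. Then there are at least $pN^{2k-2}$ proper maps with $p=(3k)^{-2k}$.

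Suppose that $h<j+q$. Let $\mathcal X\subseteq A^h\times B^{k-1-h}$ consist of the tuples whose entries form a member of $\mathcal L_h(v)$. Deal the ones of the word, from left to right, cyclically into the rows $1,\dots,h$ of a $(k-1)\times2k$ array. Deal the zeros in the same way into the other $k-1-h$ rows. Each place gets a cell of its own. If one of the two groups of rows is empty, the corresponding places lie in no window with $h$ ones, and we map them freely into the correct part. Every window with $h$ ones now occupies a transversal of the array. So Fact~\ref{fact:box} gives at least $pN^{2k-2}$ proper maps with $p=(3k)^{-2k}\alpha_h^{(2k)^{k-1}}$.

In both cases, discard the $O(N^{2k-3})$ maps that use $v$ or are not injective. If $h>j$, also discard the maps that send a window with $h-1$ ones to one of the exceptions in \eqref{eq:below}. There are $O(\alpha_{h-1})N^{2k-2}$ of these, and $\alpha_{h-1}\ll p$. At least $pN^{2k-2}/2\ge\rho N^{2k-2}$ maps remain, and each gives a path as required.
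\end{proof}

\subsection{Proof of Theorem~\ref{thm:E}}

\subsubsection{Some vertex $v$ has $j<h(v)<j+q$}
Then $q\ge2$, so $F=C^k_n$. The vertex $v$ is exceptional. Put $h=h(v)$, take the $h$-pattern from Lemma~\ref{lem:bridge}, and assign $v$ to its star. By Lemma~\ref{lem:fit}, $v$ fits the word of the star. The pattern has $hn/k+O(1)$ ones and $(k-h)n/k+O(1)$ zeros. By \eqref{eq:AB}, each of $A$ and $B$ has at least $n/k-O(\sqrt\e)N$ more good vertices than needed. Lemma~\ref{lem:embed} gives a monochromatic $C^k_n$.

\subsubsection{Every vertex $v$ has $h(v)\in\{j,j+q\}$}
Let $A_1=\{v:h(v)=j+q\}$ and $B_1=\{v:h(v)=j\}$. The good vertices of $A_1$ and $B_1$ are those of $A$ and $B$, respectively. We first find, without using stars, a $(j+q)$-pattern with $a$ ones and a $j$-pattern with $b$ zeros such that
\begin{equation}\label{eq:ab}
a+b\le N+1 .
\end{equation}

Let $F=C^k_n$. For $h\in\{j,j+q\}$, repeat a word of length $d$ with $h/q$ ones around the cycle. This is an $h$-pattern, and
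\[
a+b=\frac{(j+q)n}k+\frac{(k-j)n}k=n+\frac nd=N+1 .
\]

Let $F=P^k_n$, and write $n=kt+r$ with $0\le r<k$. Repeat the words $0^{k-j-1}1^{j+1}$ and $1^j0^{k-j}$, respectively, and keep the first $n$ letters. Then
\[
a=(j+1)t+\max\{0,r+j+1-k\},\qquad b=(k-j)t+\max\{0,r-j\}.
\]
The two maxima sum to at most $r$, because $0\le j,r\le k-1$. So $a+b\le(k+1)t+r=N+1$.

By \eqref{eq:ab}, we have $|A_1|\ge a$ or $|B_1|\ge b$. Suppose that $|A_1|\ge a$, and put $h=j+q$. For each of the $O(\sqrt\e)N$ exceptional vertices of $A_1$, turn a one of the $h$-pattern into a star. Every edge contains a one, so we can keep the stars far from each other and from the ends of a path. Each window in the word of a star has $h-1$ ones, so Lemma~\ref{lem:fit} applies. Since $|A_1|\ge a$, there are enough good vertices in $A$ for the remaining ones. There are only $(k-h)n/k+O(1)$ zeros, so by \eqref{eq:AB} there are enough good vertices in $B$. Lemma~\ref{lem:embed} gives a copy of $F$ in color $c_h$.

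Suppose that $|B_1|\ge b$, and put $h=j$. In the same way, turn a zero of the $h$-pattern into a star for each exceptional vertex of $B_1$. Each window in the word of a star has $h$ ones, so Lemma~\ref{lem:fit} applies. There are enough good vertices in $B$ because $|B_1|\ge b$, and enough in $A$ because there are only $jn/k+O(1)$ ones. Lemma~\ref{lem:embed} completes the proof.\qed

\section{Deferred Proofs}\label{sec:def}

We use the following standard consequence of the Lopsided Local Lemma of Erd\H os and Spencer~\cite{ES}. Its application to random injections is due to Lu and Sz\'ekely~\cite{LSz}. It was extended to products of injections by Kam\v cev, Sudakov and Volec~\cite{KSV}.

\begin{lemma}\label{lem:LLL}
Let $\mathcal E$ be a finite family of events, with a symmetric and reflexive relation of being \emph{related}. Suppose that every $E\in\mathcal E$ has the following two properties.
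\begin{enumerate}
\item[(i)] The probabilities of the events related to $E$ sum to at most $1/4$.
\item[(ii)] $\mathbb P(E\cap G)\le\mathbb P(E)\,\mathbb P(G)$ whenever $G$ is an intersection of complements of events in $\mathcal E$ unrelated to $E$.
\end{enumerate}
Then with positive probability no event of $\mathcal E$ occurs.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:embed}]
There are $O(\sqrt\e)N$ stars. For each in turn, choose one of the $\rho N^{2k-2}$ paths through its assigned vertex. We require that $u_1,\dots,u_{2k-2}$ are unused, and that all nonempty sets of at most $k$ of them are good. These conditions exclude only $O(\sqrt\e)N^{2k-2}$ paths, so a choice exists. All edges containing a star are now embedded.

Let $A'$ and $B'$ be the sets of unused good vertices in $A$ and $B$. Both have size at least $N/(4k)$. By assumption they can accommodate the remaining ones and zeros. Let $\phi$ be a uniformly random injection that maps the remaining ones to $A'$ and the remaining zeros to $B'$. Every edge without a star is mapped into $\K_h(A,B)$. So it suffices to avoid wrong sets.

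Let $f$ be an edge without a star, and let $t\ge1$ be the number of its positions that are not yet embedded. The image of its other positions is empty or good. Hence $O(\sqrt\e)N^t$ assignments $\psi$ of these $t$ positions make the image of $f$ wrong. For each such $\psi$ that $\phi$ can extend, let $E_\psi$ be the event that it does. This event has probability $O(N^{-t})$. Let $\mathcal E$ be the family of all these events, for all $f$. Two of them are related if their assignments share a position or a vertex.

We check (i). A position lies in at most $k$ edges, so the events using it have total probability $O(\sqrt\e)$. Now fix $u\in A'\cup B'$. As $u$ is good, the edges with $t=k$ contribute at most $n\cdot\sqrt\e N^{k-1}\cdot O(N^{-k})=O(\sqrt\e)$ to the total probability of the events using $u$. There are $O(\sqrt\e)N$ edges with $t<k$, and each contributes $O(1/N)$. Every event uses at most $k$ positions and $k$ vertices, so (i) follows.

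We check (ii). Let $\psi$ have domain $D$, and let $\psi'$ be any possible restriction of $\phi$ to $D$. Choose a permutation $\pi$ of $A'\cup B'$ that preserves $A'$, satisfies $\pi\circ\psi=\psi'$, and fixes all vertices outside $\psi(D)\cup\psi'(D)$. Let $\phi\in E_\psi\cap G$. Under $\pi\circ\phi$, every position outside $D$ either keeps its image or receives one in $\psi(D)$. So no event unrelated to $E_\psi$ newly occurs, and $\pi\circ\phi\in G$. This shows that
\[
\mathbb P(E_\psi\cap G)\le\mathbb P(\{\phi|_D=\psi'\}\cap G).
\]
Averaging over the $1/\mathbb P(E_\psi)$ choices of $\psi'$ gives (ii).

By Lemma~\ref{lem:LLL}, some $\phi$ maps no edge to a wrong set. This gives a copy of $F$ in color $c_h$.
\end{proof}

\section{Concluding Remarks}

We have determined $R(C^k_n)$ and $R(P^k_n)$ for every $k\ge3$ and all large $n$. Theorem~\ref{thm:NE} also gives the approximate structure of the colorings that come close to the bound. Our use of regularity and compactness yields no reasonable estimate for $n_0$. Some lower bound on $n$ is needed, since $C^k_{k+1}$ is a complete $k$-graph. It would be interesting to know the smallest valid $n_0$.

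The proof depends on having exactly two colors. With three colors, the graph of components in Claim~\ref{clm:tree} need not be a tree, and the argument for Lemma~\ref{lem:layer} breaks down. We have also not treated a red and a blue cycle of different lengths. There the two colors would impose different divisibility conditions on the layers.

\end{document}
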